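\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand\CC{\mathbb C}
\newcommand\PP{\mathbb P}
\newcommand\QQ{\mathbb Q}
\newcommand\ZZ{\mathbb Z}
\newcommand\UU{\mathbb U}
\newcommand\cK{\mathcal K}
\newcommand\cR{\mathcal R}
\newcommand\cS{\mathcal S}
\newcommand\fp{\mathfrak p}
\newcommand\fP{\mathfrak P}
\newcommand\Fb{\overline F}
\newcommand\Aut{\operatorname{Aut}}
\newcommand\Gal{\operatorname{Gal}}
\newcommand\St{\operatorname{St}}
\newcommand\Fr{\operatorname{Fr}}
\newcommand\arb{\operatorname{Arb}}
\newcommand\barb{\operatorname{\overline{Arb}}}

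\begin{document}

\title[Iterated Monodromy Groups]{Profinite Iterated Monodromy Groups of\\ Polarized Endomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a polarized endomorphism of a normal projective variety of any dimension in characteristic zero. Suppose that no iterate of $f$ preserves a fibration or comes from a semiabelian variety, even on a finite cover. We show that the profinite iterated monodromy group of $f$ is weakly branch and has positive Hausdorff dimension. When $f$ is post-critically finite, we show that all proper quotients of this group are virtually nilpotent, and we use this to prove an open image theorem for specializations.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $K\subseteq\CC$ be a field and let $X$ be a normal, geometrically integral, projective variety of dimension $N\geq1$ over $K$. Let $f:X\to X$ be a \emph{polarized} endomorphism, meaning that $f^*L\sim qL$ for an ample divisor $L$ and an integer $q\geq2$. Then $f$ is finite of degree $d=q^N$. Every endomorphism of $\PP^N$ of degree at least two is polarized.

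The iterated preimages of the generic point $t$ of $X$ form a rooted $d$-ary tree $T$. The absolute Galois groups of $K(X)$ and $\overline K(X)$ act on $T$. Following Adams and Hyde \cite{AH}, we write $\arb f$ and $\barb f$ for their images in $\Aut T$, the \emph{arithmetic} and \emph{geometric profinite iterated monodromy groups}. They fit into an exact sequence
\[
1\to\barb f\to\arb f\to\Gal(\widehat K_f/K)\to1,
\]
where $\widehat K_f$ is the constant field of the tower. We call $f$ \emph{post-critically finite} (PCF) if all of its iterates are \'etale over one dense open set $U\subseteq X$. For $\alpha\in U(K)$, the Galois group of $K(f^{-\infty}(\alpha))/K$ is then a subgroup of $\arb f$, well defined up to conjugacy.

A dynamical analogue of Serre's open image theorem has two parts. One must describe the generic group $\barb f$, and one must show that it is attained by specializations. In this paper we address both in arbitrary dimension, with no assumption on the monodromy group of $f$ itself.

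\subsection{Results}

Some maps have small groups for structural reasons. For products and symmetric products of rational functions, and for Latt\`es maps, the group induced on level $n$ of $T$ has order $\exp(o(d^n))$. We set aside all maps with structure of this kind.

\begin{definition}\label{def:special}
A \emph{lift} of $f$ is an endomorphism $f'$ of a normal complex variety $X'$, with a finite surjection $\pi:X'\to X_\CC$ such that $\pi f'=f^r\pi$ for some $r\geq1$. We say $f$ is \emph{special} if some lift is semiconjugate, by a dominant rational map $X'\dashrightarrow Y$ with $\dim Y>0$, to a rational self-map $g$ of $Y$ such that either
\begin{enumerate}
\item $\dim Y<N$, or
\item $Y$ is a semiabelian variety and $g$ is an isogeny followed by a translation.
\end{enumerate}
\end{definition}

On $\PP^1$ the special maps are the power, Chebyshev, and Latt\`es maps. Our first result says that every nonspecial map has a large group.

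\begin{theorem}\label{thm:branch}
If $f$ is not special, then $G=\barb f$ has an infinite closed normal subgroup $\cK$ with $\cK^d\subseteq\cK$, where $\cK^d$ acts on the $d$ subtrees below the root. In particular, $G$ is weakly branch, and
\begin{enumerate}
\item $G$ has positive Hausdorff dimension: there is a $c>0$ such that its image on level $n$ has order at least $\exp(cd^n)$ for all $n\geq1$;
\item the centralizer of $G$ in $\Aut T$ is trivial, so the outer action of $\Gal(\widehat K_f/K)$ on $G$ is faithful.
\end{enumerate}
\end{theorem}

For PCF maps we also control the normal subgroups.

\begin{theorem}\label{thm:quotients}
If $f$ is PCF and not special, then the quotient of $\barb f$ by any nontrivial closed normal subgroup is virtually nilpotent.
\end{theorem}

These two results yield Hilbert irreducibility for the entire infinite tower.

\begin{theorem}\label{thm:open}
Let $K$ be a number field and let $f$ be PCF and not special. There are a finite extension $K'/K$, finitely many primes $\fP$ of $K'$, and nonempty open sets $W_\fP\subseteq U(K'_\fP)$ such that
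\[
\Gal(K'(f^{-\infty}(\alpha))/K')=\arb f
\]
for every $\alpha\in X(K')$ lying in all the $W_\fP$. If $X=\PP^N$, this equality therefore holds for a positive proportion of the points of $\PP^N(K')$, ordered by height.
\end{theorem}

On projective space the hypothesis can be checked directly. A hypersurface is \emph{post-critical} if it is the image of a component of the critical locus under some $f^n$ with $n\geq1$.

\begin{proposition}\label{prop:criterion}
An endomorphism $f$ of $\PP^N_\CC$ of degree at least two is not special provided that
\begin{enumerate}
\item no nonempty proper Zariski closed set $Z$ satisfies $f^{-1}(Z)=Z$, and
\item every periodic cycle of post-critical hypersurfaces has a member $P$ such that $f^*P$ has a component of multiplicity one which is not post-critical.
\end{enumerate}
\end{proposition}

This applies to Koch's PCF maps \cite{Koc} whose fixed points parametrize the polynomials $ax^q+b$ with a critical point of period $m$.

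\begin{corollary}\label{cor:koch}
Let $m\geq3$ and $q\geq2$. View $\PP^{m-2}$ as the space of nonconstant tuples $(z_i)_{i\in\ZZ/m\ZZ}$ modulo translation and scaling, and define $f$ by $f(z)_{i+1}=(z_i-z_0)^q$. Then Theorems \ref{thm:branch}, \ref{thm:quotients}, and \ref{thm:open} apply to $f$.
\end{corollary}

\subsection{Related work}

On $\PP^1$, Pink \cite{Pi} computed $\barb f$ for quadratic polynomials, and Adams and Hyde \cite{AH} did so for all unicritical polynomials. In both works, branching and Hausdorff dimension are read off from explicit recursions. Adams and Hyde raise the questions of general PCF maps, of faithfulness of the outer action, and of specialization when $\barb f$ is not pronilpotent. Since then, Zhu \cite{Zhu} has shown that polynomials whose finite critical points all wander have regular branch groups, and Juul \cite{Ju} has treated maps with monodromy $S_d$ under parity conditions. Fari\~na-Asategui \cite{FA} proved that $\widehat K_f/K$ is finite when $\barb f$ is branch.

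In higher dimension, groups of individual PCF maps of $\PP^2$ were computed by Belk and Koch \cite{BK} and by Nekrashevych \cite{Ne}. Zhang \cite{Zha} studies the monodromy of iterates of a general endomorphism of $\PP^N$. The difficulty for $N\geq2$ is that inertia along a periodic divisor can have nontrivial sections at exponentially many vertices of a level, whereas on a curve there are boundedly many. Product maps show that this can prevent branching, so any proof has to detect fibrations.

Bridy, Doyle, Ghioca, Hsia, and Tucker \cite{BDGHT} asked when specializations have finite index for self-maps of arbitrary varieties. For PCF maps of $\PP^1$, surjective specializations were obtained by Benedetto, Ghioca, Juul, and Tucker \cite{BGJT} when the group is pro-$p$, and by Adams \cite{Ad} when $\barb f$ has open Frattini subgroup. Theorem~\ref{thm:open} requires no condition of this sort.

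Several of our tools adapt known ideas. Section~\ref{sec:orbifold} combines an area estimate in the style of Briend and Duval \cite{BD} with Gromov's theorem \cite{Gr}; see \cite{MYY} for related results on log Calabi--Yau pairs. The fibration in Section~\ref{sec:blocks} is modeled on the Shafarevich maps of Campana and Koll\'ar. The supports in Section~\ref{sec:branching} are a version of Wilson's structure lattice \cite{Wi}, developed further in \cite{CRW}. Section~\ref{sec:special} uses arguments in the spirit of Kov\'acs \cite{Kov} on primitive groups and of Kisin \cite{Ki} on tame Galois actions.

\subsection{Directions for future work}

We do not treat fibered maps, although some skew products should also have weakly branch groups. We expect Theorem~\ref{thm:open} to hold with $K'=K$. Our proof uses the extension only to obtain several primes with the same completion. We also do not determine $\widehat K_f$.

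\subsection{Overview}

Section~\ref{sec:prelim} fixes notation. Sections~\ref{sec:orbifold} and~\ref{sec:blocks} contain the geometry: a nonspecial map has a finite orbifold fundamental group and no balanced self-similar block system. Section~\ref{sec:branching} deduces Theorems~\ref{thm:branch} and~\ref{thm:quotients} by group theory. Section~\ref{sec:special} proves Theorem~\ref{thm:open}, and Section~\ref{sec:PN} treats projective space.

\section{Preliminaries}\label{sec:prelim}

The group $G=\barb f$ does not change when we extend scalars to $\CC$, so we work over $\CC$ except in Section~\ref{sec:special}. All subgroups of profinite groups are closed, including commutator subgroups and subgroups given by generators. Note that lifts of a nonspecial map, in particular its iterates, are nonspecial.

\subsection{Self-similarity}

Let $F=\CC(X)$ and let $t\in X(F)$ be the generic point. As in \cite[Sec.~3]{AH}, choose \emph{paths} $\lambda_1,\dots,\lambda_d\in\Aut(\Fb/\CC)$ carrying $t$ to its $d$ preimages. For a word $v=i_1\cdots i_n$ put $\lambda_v=\lambda_{i_1}\cdots\lambda_{i_n}$ and $t_v=\lambda_v(t)$. This identifies $f^{-n}(t)$ with the set $V_n$ of words of length $n$, and the boundary $\partial T$ with the set of infinite words. We write $\St_n$ for the pointwise stabilizer of $V_n$, and put
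\[
v_n=1^n\in V_n,\qquad \xi=111\cdots\in\partial T,\qquad \sigma=\lambda_1^{-1}.
\]
The automorphism $\sigma$ restricts to $f^*$ on $F$. If $E/F$ is finite and $\sigma E\subseteq E$, then $f$ lifts to the normalization of $X$ in $E$. If such an $E$ has a $\sigma$-stable subfield of transcendence degree strictly between $0$ and $N$ over $\CC$, then $f$ is special.

The \emph{section} $g|_v=\lambda_{gv}^{-1}g\lambda_v$ of $g\in G$ satisfies $g(vw)=g(v)\,g|_v(w)$. For a subgroup $H$, let $H_v$ be the stabilizer of $v$, and put
\[
H|_v=\{h|_v:h\in H_v\},\qquad \phi^n(H)=H|_{v_n}.
\]
The group $G$ is transitive on each level, and $G|_v=G$ for all $v$. Let $R_v$ be the kernel of the section map $G_v\to G$. If $M$ is normal in $G$, then so is $\phi^n(M)$, and $M|_v=\phi^n(M)$ for all $v\in V_n$. For any subgroup $H$,
\begin{equation}\label{eq:orbits}
|Hv_{n+m}|=|Hv_n|\cdot|\phi^n(H)v_m|.
\end{equation}
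The image of $\phi^n(H)$ modulo $\St_m$ depends only on the image of $H$ modulo $\St_{n+m}$. Hence $\phi$ commutes with decreasing intersections and with closures of increasing unions.

\subsection{Inertia}

A prime divisor of $X$ is \emph{post-critical} if some iterate of $f$ is branched over it. These divisors lie in finitely many forward orbits. If $P$ is not post-critical, then $f^*P$ is reduced and none of its components is post-critical. With $\deg P=P\cdot L^{N-1}$ we have $\deg f^*P=q\deg P$.

\begin{lemma}\label{lem:wandering}
Let $P$ be a prime divisor which is not preperiodic, and put $P_i=f^i(P)$. There is a $j\geq1$ such that $f^*P_i$ is reduced for all $i\geq j$ and $f^*P_j$ has a component which is not post-critical.
\end{lemma}

\begin{proof}
For large $i$ the divisor $f^*P_i$ is reduced, and no post-critical divisor other than $P_{i-1}$ maps to $P_i$. If the lemma fails, then $f^*P_i=P_{i-1}$ for all large $i$. So $\deg P_i=q^{-1}\deg P_{i-1}$ for all large $i$, which is impossible for positive integers.
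\end{proof}

By a \emph{valuation} we mean an extension to $\Fb$ of the valuation of a prime divisor $P$ of $X$. Its inertia group $I\cong\widehat\ZZ$ acts on $T$, and we use the same name for its image in $G$. Each $t_v$ specializes to the generic point of a prime divisor $P_v$. As $v$ runs over $V_n$, the $P_v$ run over the components of $f^{n*}P$, and $e_v=[I:I_v]$ is the multiplicity of $P_v$. The group $I|_v$ is an inertia group over $P_v$.

\begin{definition}
A vertex $u$ is \emph{free} for the valuation if $P_u$ is not post-critical. Let $\nu(P)$ be the greatest common divisor of the $e_u$ with $u$ free, with $\nu(P)=0$ if no vertex is free. A finite extension of $F$ is \emph{admissible} if its ramification indices over every prime divisor $P$ divide $\nu(P)$.
\end{definition}

If $u$ is free, then $I_u\subseteq R_u$, and each descendant $w$ of $u$ is free with $e_w=e_u$. By Lemma~\ref{lem:wandering}, $\nu(P)=1$ for all but finitely many $P$. If $f^n$ has ramification index $e$ along $Q$, then
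\begin{equation}\label{eq:nu}
\nu(f^n(Q))\mid e\,\nu(Q).
\end{equation}

\section{The invariant orbifold}\label{sec:orbifold}

Relation \eqref{eq:nu} says that $f$ is a self-map of the orbifold $(X,\nu)$. In this section we show that this orbifold has a finite fundamental group unless $f$ is special.

\begin{proposition}\label{prop:orbifold}
If $f$ is not special, then the admissible extensions of $F$ have bounded degree.
\end{proposition}

Let $X^\circ$ be the smooth locus of $X$ with the divisors $\nu(P)\neq1$ removed. Let $\Gamma$ be the quotient of $\pi_1(X^\circ)$ by the relations $\gamma_P^{\nu(P)}=1$, where $\gamma_P$ is a meridian around $P$. By purity, admissible extensions correspond to subgroups of finite index in $\Gamma$. So it suffices to show that $\Gamma$ is finite.

Put $X_n^\circ=X^\circ\cap f^{-n}(X^\circ)$. The inclusion induces a surjection $\pi_1(X_n^\circ)\to\Gamma$ whose kernel is normally generated by the elements $\gamma_Q^{\nu(Q)}$. By \eqref{eq:nu}, the map $f^n:X_n^\circ\to X^\circ$ therefore induces an endomorphism of $\Gamma$.

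\begin{lemma}\label{lem:growth}
The group $\Gamma$ is virtually nilpotent.
\end{lemma}

\begin{proof}
Let $\widetilde X\to X^\circ$ be the covering with group $\Gamma$. Give both spaces the metric induced by a Fubini--Study form $\omega$ for a multiple of $L$. The dynamical degrees of $f$ are $1,q,\dots,q^N$, so the topological degree is dominant. Hence the sets $f^{-n}(z)$ equidistribute, for almost every $z$, to a probability measure $\mu$ giving no mass to proper subvarieties (apply \cite{DNT} on a resolution of $X$). Choose a ball $D\subseteq X^\circ$ and a smooth function $\chi\geq0$, compactly supported in $D$, with $\int\chi\,d\mu>0$.

Loops in $D$ are trivial in $\Gamma$, so $f^n$ lifts to a map $s_n:D\cap X_n^\circ\to\widetilde X$. Define
\[
u_n(z)=\sum_{s_n(x)=z}\chi(x),\qquad z\in\widetilde X.
\]
This function is bounded. Off a proper analytic subset it is locally a sum of functions $\chi\circ h$, with $h$ an inverse branch of $f^n$, and each branch contributes on at most one sheet of $\widetilde X$. By Cauchy--Schwarz,
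\[
\int_{\widetilde X}|du_n|\leq Cd^{n/2}\Big(\int_X i\partial\chi\wedge\bar\partial\chi\wedge(f^{n*}\omega)^{N-1}\Big)^{1/2}
\leq C'd^{n/2}q^{(N-1)n/2}=C'd^nq^{-n/2}.
\]
The exceptional set has real codimension at least two, so $u_n\in W^{1,1}_{\rm loc}(\widetilde X)$.

Fix a finite symmetric generating set $S$ of $\Gamma$ and a small ball $D'\subseteq\widetilde X$. Choose a connected, relatively compact, smooth domain containing $D'$ and all $sD'$ with $s\in S$. Summing the Poincar\'e inequality over the translates of this domain gives
\[
\int_{D'}\sum_{s\in S}\sum_{\gamma\in\Gamma}|u_n(\gamma sz)-u_n(\gamma z)|\,dz\leq C''d^nq^{-n/2}.
\]
On the other hand, equidistribution gives $\int_{D'}\sum_\gamma u_n(\gamma z)\,dz\geq cd^n$ for large $n$. So there is a $z\in D'$ such that the function $m(\gamma)=u_n(\gamma z)$ is nonzero and satisfies
\[
\|m(\cdot\,s)-m\|_1\leq C'''q^{-n/2}\|m\|_1\qquad(s\in S).
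\]
The support of $m$ has at most $d^n$ elements. If $\gamma$ has length at most $q^{n/2}/C'''$, then $\|m(\cdot\,\gamma)-m\|_1\leq\|m\|_1$, so the supports of $m$ and $m(\cdot\,\gamma)$ meet. There are at most $d^{2n}$ such $\gamma$. Thus $\Gamma$ has polynomial growth, and Gromov's theorem \cite{Gr} applies.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:orbifold}]
Suppose $\Gamma$ is infinite. For suitable $m$, the subgroup $\Gamma'$ generated by $m$th powers is nilpotent of finite index, so $H^1(\Gamma',\QQ)\neq0$. It is stable under every endomorphism of $\Gamma$. Hence $f$ lifts to a map $f'$ of the corresponding normal cover $X'$.

Let $W\subseteq X'$ be the preimage of $X^\circ$, and let $H\subseteq H^1(W,\QQ)$ be the smallest mixed Hodge substructure containing $H^1(\Gamma',\QQ)$. Restriction to a dense Zariski open subset of $W$ is injective on $H^1$. On such a subset $f'^*$ preserves $H^1(\Gamma',\QQ)$ and respects mixed Hodge structures, so it preserves $H$. Let $J\neq0$ be the quotient of the quasi-Albanese variety of $W$, with connected kernel, which corresponds to $H$. Then $W\to J$ semiconjugates $f'$ to an isogeny followed by a translation. Call this map $g$.

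The closure $Y$ of the image of $W$ has positive dimension and $g(Y)=Y$. If $\dim Y<N$, then $f$ is special. Otherwise let $J_0$ be the connected stabilizer of $Y$. The map $g$ descends to $Y/J_0$, which is a point or has log general type \cite{Ab}. A variety of log general type has no dominant self-morphism of degree $d>1$ \cite[Ch.~11]{Ii}, so $J_0\neq0$. Thus either $0<\dim Y/J_0<N$, or $Y$ is a translate of $J_0$. In both cases $f$ is special.
\end{proof}

\section{Self-similar blocks}\label{sec:blocks}

An invariant fibration partitions $\partial T$ into blocks which are permuted by $G$. Here we prove a converse.

\begin{definition}
A \emph{block group} is a subgroup $B$ with $G_\xi\subseteq B\subseteq G$ and $\phi(B)=B$. Its \emph{blocks} are the sets $gB\xi\subseteq\partial T$. Put $B_n=\langle G_{v_n},B\rangle$. We say $B$ is \emph{balanced} if there is a $c\geq0$ with $B_{n+c}\subseteq G_{v_n}B$ for all $n$.
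\end{definition}

Since $R_{v_n}\subseteq B$, an element $g\in G_{v_n}$ lies in $B$ if and only if $g|_{v_n}$ does. By \eqref{eq:orbits} we have $|Bv_n|=b^n$, where $b=|Bv_1|$. Moreover $b=1$ exactly when $B=G_\xi$, and $b=d$ exactly when $B=G$.

\begin{proposition}\label{prop:blocks}
If $f$ is not special, then the only balanced block groups are $G_\xi$ and $G$.
\end{proposition}

Suppose that $f$ is not special and that $B$ is balanced with $1<b<d$. We reach a contradiction in two cases, according to whether the following condition holds:
\begin{quote}
$(*)$: For some valuation and some free vertex $u$, the group $I_u$ acts nontrivially on a block which meets $u\,\partial T$.
\end{quote}

\subsection{The ramified case}

Assume $(*)$. Let $Y_n$ be the normalization of $X$ in the fixed field of $B_n$, so that $f^n$ factors as
\[
X\xrightarrow{\ \beta_n\ }Y_n\xrightarrow{\ \alpha_n\ }X.
\]
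Put $y_n=\beta_n(t_{v_n})$. Since $B$ is balanced, $\bigcap B_n=B$. So $F_B=\bigcup\CC(y_n)$ is the fixed field of $B$, an infinite extension of $F$.

\begin{lemma}\label{lem:curve}
There is a nonconstant map $h:\PP^1\to X$ over $\Fb$ with $h(0)=t$ which lifts, for every $n$, to a map $h_n:\PP^1\to Y_n$ with $h_n(0)=y_n$.
\end{lemma}

\begin{proof}
The group $I_u$ stabilizes every block which meets $u\,\partial T$, and the union of these blocks is open. So $(*)$ gives a vertex $w$, moved by $I_u$, such that $I_u$ stabilizes every block meeting $w\,\partial T$.

Let $w'=gv_n$ be a descendant of $w$. Then $I_u\subseteq gBg^{-1}\subseteq gB_ng^{-1}$. Hence the ramification index of $\beta_n$ along $P_{w'}$ is at least
\[
[I_u:I_u\cap I_{w'}]\geq\max(2,\,e_{w'}/e_u).
\]
It follows that the ramification divisor of $\beta_n$ is at least $\frac1{2e_u}(f^{n-|w|})^*P_w$, and so has degree at least $c_1q^n$ for some $c_1>0$.

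Let $C\subseteq X_{\Fb}$ be a general complete intersection curve through $t_{v_n}$, cut out by a fixed multiple of $L$. It avoids the singular locus of $X$ and the preimage of the singular locus of $Y_n$. For large $n$ the ramification formula gives
\[
-K_{Y_n}\cdot\beta_{n*}C\geq c_2q^n,\qquad\text{while}\qquad \alpha_n^*L\cdot\beta_{n*}C=q^n\,L\cdot C.
\]
By the theorem of Miyaoka and Mori \cite[II.5.14]{Kol}, there is a rational curve through $y_n$ whose $\alpha_n^*L$-degree is at most $2N$ times the ratio of the second number to the first. This bound is independent of $n$.

The nonconstant maps $(\PP^1,0)\to(X,t)$ whose degree obeys this bound form a scheme of finite type over $\Fb$. Those which lift to $(Y_n,y_n)$ form a decreasing sequence of nonempty constructible subsets. Since $\Fb$ is uncountable, these subsets have a common $\Fb$-point.
\end{proof}

We now turn this curve into a fibration. Let $\UU\supseteq\Fb$ be algebraically closed of countably infinite transcendence degree over $\CC$. Define
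\[
\cS=\{\tau\in\Aut(\UU/\CC):\ \tau(F_B)E=F_BE\text{ for some finitely generated }E/\CC\},
\qquad k=\bigcap_{\tau\in\cS}\tau(\Fb).
\]
The set $\cS$ is a group containing $\Aut(\UU/\Fb)$. It contains any extension of $\lambda_1$, because $\lambda_1(F_B)=F_B(t_{v_1})$. Thus $k$ is an algebraically closed subfield of $\Fb$ with $\sigma k=k$.

\begin{lemma}\label{lem:field}
We have $\CC\subsetneq k\subsetneq\Fb$.
\end{lemma}

\begin{proof}
Let $h$ be defined over the finite extension $F'/F$, and let $z\in\UU$ be transcendental over $\Fb$. The point $y_n'=h_n(z)$ specializes to $y_n$, so it is generic in $Y_n$ over $\CC$. The map $\alpha_n$ is \'etale at $y_n$ and at $y_n'$. Hence $h_n$ is the only lift of $h$ with value $y_n$ at $0$, and also the only lift with value $y_n'$ at $z$. Therefore the $h_n$ are compatible and $F'(z,y_n)=F'(z,y_n')$. Any $\tau\in\Aut(\UU/\CC)$ with $\tau(y_n)=y_n'$ for all $n$ then lies in $\cS$. Since $\tau(t)=h(z)\notin X(\Fb)$, we get $k\neq\Fb$.

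Next choose $\tau_0\in\cS$ so that the locus $W$ of $\tau_0(t)$ over $\Fb$ has the largest possible dimension. Let $\tau\in\cS$. There is a $\rho\in\Aut(\UU/\Fb)$ such that $x=\rho\tau_0(t)$ is generic in $W$ over $\Fb\cdot\tau(\Fb)$. The locus of $x$ over $\tau(\Fb)$ is geometrically irreducible and contains $W$. Its dimension is at most $\dim W$, by maximality applied to $\tau^{-1}\rho\tau_0$. So it equals $W$. Thus $W$ is defined over every $\tau(\Fb)$, and hence over $k$.

If $k=\CC$, then $W=X$, because $W$ contains a point which is generic over $\CC$. Then $\tau_0(F_B)$ and $\Fb$ are linearly disjoint over $\CC$. But $\tau_0(F_B)\Fb$ is finitely generated over $\Fb$, since $\tau_0\in\cS$. This forces $[F_B:F]<\infty$, a contradiction.
\end{proof}

The stabilizer of $k$ in $\Gal(\Fb/F)$ is open, since $k$ is the algebraic closure of a finitely generated field. Let $E$ be its fixed field. Then $\sigma E$ is the fixed field of the stabilizer of $k$ in the larger group $\Gal(\Fb/\sigma F)$, so $\sigma E\subseteq E$. The conjugates over $E$ of an element of $k$ lie in $k$, so $k$ is algebraic over $E\cap k$. By Lemma~\ref{lem:field}, the $\sigma$-stable field $E\cap k$ shows that $f$ is special. This is a contradiction.

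\subsection{The unramified case}

Now assume that $(*)$ fails. Put $E_n=\CC(t_w:w\in Bv_n)$.

\begin{lemma}\label{lem:bounded}
The degrees $[E_n:\CC(t_{v_n})]$ are bounded.
\end{lemma}

\begin{proof}
Fix a valuation, and let $u$ be a free vertex at or below $v=v_{n+c}$. Choose $g\in G_v$ with $g\xi\in u\,\partial T$. For $\beta\in B$ we have $\beta^{-1}g\in B_{n+c}\subseteq G_{v_n}B$, so the block $gB\xi$ contains a point below $\beta v_n$. Since $(*)$ fails, $I_u$ fixes $\beta v_n$. Thus $I_u$ fixes $E_n$.

The greatest common divisor of the indices $[I_v:I_u]$ over such $u$ is $\nu(P_v)$. Hence $E_n(t_v)$ is an admissible extension of $\CC(t_v)\cong F$. Now apply Proposition~\ref{prop:orbifold}.
\end{proof}

We have $E_n\subseteq E_{n+1}$ and $\lambda_1E_n\subseteq E_{n+1}$. By the lemma there is an $a$ such that $\lambda_1E_n=E_{n+1}$ for $n\geq a$. Put $E=E_a$. Then $\sigma E\subseteq E$, so the extension $E/\CC(t_{v_a})$ defines a cover $\pi:X'\to X$ with a lift $f'$.

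The group $B$ acts on $E_{a+j}=\sigma^{-j}E$ through a finite group of order at least $b^{a+j}$. Let $\Lambda_j\subseteq\Aut(E/\CC)$ be the conjugate of this finite group by $\sigma^j$. Since $\phi(B)=B$, the $\Lambda_j$ increase. Their union $\Lambda$ is infinite. By construction, for each $\gamma'\in\Lambda$ there is a $\gamma\in\Lambda$ with
\begin{equation}\label{eq:equivariant}
\gamma'\sigma=\sigma\gamma\quad\text{on }E.
\end{equation}
So the fixed field $E^\Lambda$ is $\sigma$-stable. Its transcendence degree is less than $N$, and $f$ is not special, so $E^\Lambda=\CC$.

The group $\Lambda_j$ acts on $X'$ by deck transformations of $f^{a+j}\pi$. Hence $\Lambda$ lies in the algebraic group of automorphisms of $X'$ preserving the numerical class of $\pi^*L$. Let $J$ be the identity component of the Zariski closure of $\Lambda$. Since $E^\Lambda=\CC$, Rosenlicht's theorem shows that $J$ has a dense orbit.

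The finite subgroups of a complex algebraic group have abelian subgroups of bounded index \cite{MZ}. So for some $m$ the $m$th powers of elements of $\Lambda$ commute, and therefore $J$ is commutative. The dense orbit is then a torsor under $J$. Taking Zariski closures in \eqref{eq:equivariant} gives an endomorphism $\psi$ of $J$ with $f'(\gamma x)=\psi(\gamma)f'(x)$. Thus $f'$ acts on the dense orbit by an isogeny followed by a translation.

This map descends to the quotient of $J$ by its maximal unipotent subgroup. That quotient is semiabelian, and it is nonzero because $J$ has nontrivial torsion. So $f$ is special. This contradiction completes the proof of Proposition~\ref{prop:blocks}.\qed

\section{Normal subgroups and branching}\label{sec:branching}

Throughout this section $f$ is not special. We first show that deep sections of a normal subgroup are trivial or transitive. We then construct a block system on which $G$ branches, and use Proposition~\ref{prop:blocks} to show that its blocks are points.

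\subsection{Open subgroups}

Let $G^0$ be the normal subgroup generated by the groups $I_u$, over all valuations and all free vertices $u$. The finite subextensions of its fixed field are admissible, so $G^0$ is open by Proposition~\ref{prop:orbifold}. Transporting valuations by $\lambda_1$ shows that $\phi(G^0)\supseteq G^0$. So the groups $\phi^n(G^0)$ stabilize at an open normal subgroup $G^1$ with $\phi(G^1)=G^1$.

\begin{lemma}\label{lem:open}
The group $G^1$ is transitive on $\partial T$ and contains every $R_v$. If $H$ is open and normal in $G$, then $\phi^n(H)\supseteq G^1$ for all large $n$.
\end{lemma}

\begin{proof}
We have
\[
[G:\phi^n(H)]=[G_{v_n}:H_{v_n}R_{v_n}]\leq[G_{v_n}:H_{v_n}]\leq[G:H].
\]
After replacing $H$ by some $\phi^m(H)$, equality holds for all $n$. Then $H$ is transitive and contains every $R_v$. Hence $H\supseteq G^0$, which proves the second claim. For $H=G^1$ no replacement is needed, which proves the first.
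\end{proof}

Let $F^1$ be the fixed field of $G^1$. Then $\lambda_1F^1$ is the fixed field of $G^1_{v_1}$, so $\sigma F^1\subseteq F^1$. As $G^1$ is transitive, the corresponding lift of $f$ has preimage tree $T$ and geometric group $G^1$. It is PCF if $f$ is. In Sections~\ref{sec:depth} and~\ref{sec:supports} we replace $f$ by this lift. By Lemma~\ref{lem:open}, we may thus assume that
\begin{equation}\label{eq:minimal}
H|_v=G\quad\text{for every open subgroup $H$ and all sufficiently long words $v$.}
\end{equation}

\subsection{Depth}\label{sec:depth}

The \emph{depth} $\delta(M)$ of a normal subgroup $M$ is the least $n$ such that $\phi^n(M)$ is transitive on $\partial T$, or $\infty$ if there is no such $n$. Note that $\delta(\phi^m(M))=\max(\delta(M)-m,0)$.

\begin{lemma}\label{lem:uniform}
For each $m\geq1$ there are an integer $n_0$ and a normal subgroup $M_0$ with $M_0\St_m=G$ which have the following property. Every normal subgroup $M$ which is transitive on $V_{n_0}$ is transitive on $\partial T$, and satisfies $\phi^n(M)\supseteq M_0$ for $n\geq n_0$. If $f$ is PCF, we may take $M_0=G$.
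\end{lemma}

\begin{proof}
Fix a valuation over $P$ and a free vertex $u$. We claim that for all large $n$, every normal subgroup $M$ which is transitive on $V_n$ satisfies $\phi^n(M)\supseteq I_u$.

Transport the valuation by $\lambda_{v_n}$, to get an inertia group $I'$ over $f^n(P)$. The subgroup $I'_{v_nu}$ has section $I_u$ at $v_n$. Its index in $I'$ is $\epsilon_ne_u$, where $\epsilon_n$ is the ramification index of $f^n$ along $P$. For large $n$ there is a $w\in V_n$, free for the new valuation, with $[I':I'_w]$ dividing $\epsilon_ne_u$. Indeed, if $P$ is not preperiodic, Lemma~\ref{lem:wandering} gives a free vertex of index $1$ at level $n-j+1$. If $P$ is preperiodic, write $f^n(P)=f^i(P)$ with $i$ bounded; then $P_u$ gives a free vertex of index $\epsilon_ie_u$ at level $i+|u|$. In both cases take $w$ to be a descendant at level $n$.

Since $I'$ is procyclic, $I'_{v_nu}\subseteq I'_w\subseteq R_w$. Choose $y\in M$ with $yw=v_n$. For $g\in I'_{v_nu}$, the element $g\cdot yg^{-1}y^{-1}\in M$ fixes $v_n$ and has section $g|_{v_n}$ there. This proves the claim.

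By \eqref{eq:minimal} there is an $a$ with $\phi^a(G^0)=G$. Choose finitely many $I_u$ whose normal closure $M_1$ agrees with $G^0$ modulo $\St_{a+m}$, and put $M_0=\phi^a(M_1)$. If $f$ is PCF, only finitely many divisors have nontrivial inertia, and we can arrange that $M_1=G^0$. By the claim there is an $n_0$ such that, for $n\geq n_0$, transitivity of $M$ on $V_n$ implies $\phi^n(M)\supseteq M_0$. As $M_0$ is transitive on $V_1$, it then follows from \eqref{eq:orbits} that $M$ is transitive on $V_{n+1}$. We conclude by induction.
\end{proof}

Take $n_0$ as in the lemma for $m=1$. Then $\delta(M)<\infty$ if and only if some $\phi^n(M)$ is transitive on $V_{n_0}$. So finite depth is witnessed in a finite quotient of $G$. In particular, the closure of the union of a chain of normal subgroups of infinite depth has infinite depth. By \eqref{eq:orbits}, a normal subgroup of infinite depth has at least $2^{\lfloor n/n_0\rfloor}$ orbits on $V_n$.

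\begin{lemma}\label{lem:commutator}
Let $M$ and $M'$ be normal subgroups of $G$.
\begin{enumerate}
\item If $M\neq1$ and $\phi^r(M)\supseteq M$ for some $r\geq1$, then $\delta(M)<\infty$.
\item There is a constant $c_0$, depending only on $G$, with $\delta([M,M'])\leq\max(\delta(M),\delta(M'))+c_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose $\delta(M)=\infty$. The closure $M^+$ of $\bigcup_n\phi^{rn}(M)$ has infinite depth and satisfies $\phi^r(M^+)=M^+$. Then $M^+G_\xi$ is a block group for $f^r$, and it is balanced because $M^+$ is normal. It is not $G$, since $M^+$ is intransitive. It is not $G_\xi$, since $M^+\neq1$. This contradicts Proposition~\ref{prop:blocks}.

(2) The group $G$ is not abelian: it is transitive, and some $R_v$ is nontrivial because $G^0\neq1$. By (1), $[G,G]$ has finite depth. This is witnessed modulo some $\St_m$. For the group $M_0$ which Lemma~\ref{lem:uniform} attaches to this $m$, the group $[M_0,M_0]$ therefore has finite depth. Finally,
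\[
\phi^n([M,M'])\supseteq[\phi^n(M),\phi^n(M')]\supseteq[M_0,M_0]
\]
as soon as $n$ exceeds both depths by a fixed constant.
\end{proof}

\begin{proposition}\label{prop:dichotomy}
If $M$ is normal in $G$, then either $\delta(M)<\infty$ or $\phi^n(M)=1$ for all large $n$. In the second case $M$ is finite.
\end{proposition}

\begin{proof}
By Zorn's lemma, each normal subgroup of infinite depth lies in a maximal one. Let $M_1,\dots,M_s$ be distinct maximal ones, with $s\geq2$, and put $M^i=\bigcap_{j\neq i}M_j$. Each $M_iM_j$ with $j\neq i$ has finite depth. The group $M_iM^i$ contains their iterated commutator, so it has finite depth by Lemma~\ref{lem:commutator}(2).

Hence there is a $C$, independent of $n$, such that $M^i$ has at most $C$ orbits on $V_n/M_i$, all of the same size. It acts trivially on $V_n/M_j$ for $j\neq i$. So the image of $V_n$ in $\prod_iV_n/M_i$ has at least $C^{-s}2^{s\lfloor n/n_0\rfloor}$ elements. Letting $n\to\infty$ gives $s\leq n_0\log_2d$. Thus there are only finitely many maximal normal subgroups of infinite depth.

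Each $\phi(M_i)$ lies in some $M_j$. So if $\delta(M)=\infty$, there are $a\geq0$, $r\geq1$, and $i$ with $\phi^a(M)\subseteq M_i$ and $\phi^r(M_i)\subseteq M_i$. The group $\bigcap_n\phi^{rn}(M_i)$ is fixed by $\phi^r$ and has infinite depth, so it is trivial by Lemma~\ref{lem:commutator}(1). By compactness, $\phi^{rn}(M_i)\subseteq\St_r$ for all large $n$. By \eqref{eq:orbits} these normal subgroups fix $\xi$, so they are trivial. Finally, $\phi^n(M)=1$ implies $M\cap\St_n=1$.
\end{proof}

\subsection{Supports}\label{sec:supports}

A subgroup $M\subseteq G$ is \emph{locally normal} if its normalizer is open. By \eqref{eq:minimal} and Proposition~\ref{prop:dichotomy}, for all sufficiently long $v$ the group $M|_v$ is normal in $G$, and is either trivial or transitive. Define
\[
Z(M)=\{\eta\in\partial T: M|_v\text{ is infinite for every prefix $v$ of $\eta$}\}.
\]
This set is open and closed. It does not change when $M$ is replaced by its intersection with an open subgroup. For large $n$ the group $M\cap\St_n$ acts trivially outside $Z(M)$. In particular, $Z(M)$ is empty only if $M$ is finite. Moreover,
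\begin{equation}\label{eq:meet}
Z(M\cap M')=Z(M)\cap Z(M').
\end{equation}
To see this, shrink $M$ and $M'$ so that they normalize each other. Then $M\cap M'\supseteq[M,M']$, and we apply Lemma~\ref{lem:commutator}(2) to deep sections.

Let $Z_0$ be the intersection of all the sets $Z(M)$ which contain $\xi$, and put $B=\{g\in G:g\xi\in Z_0\}$.

\begin{lemma}\label{lem:B}
The set $B$ is a block group, and $B\neq G$.
\end{lemma}

\begin{proof}
The family of sets $Z(M)$ is $G$-invariant, so $g\xi\in Z_0$ is equivalent to $gZ_0\subseteq Z_0$. Thus $B$ is a closed subsemigroup of a compact group, and hence a subgroup. It contains $G_\xi$. We have $Z(M)\cap 1\partial T=1Z(\phi(M))$, and $\phi$ maps the set of locally normal subgroups onto itself. So $Z_0\cap1\partial T=1Z_0$, which gives $\phi(B)=B$.

Suppose $B=G$. Then every nonempty $Z(M)$ is all of $\partial T$, so each $R_{v_n}$ is finite. These groups have orders $|R_{v_1}|^n$, which tend to infinity. Each has finitely many conjugates, so its normal closure is finite by Dietzmann's lemma. Hence every open normal subgroup of $G$ contains a nontrivial finite normal subgroup of $G$. We can therefore choose an infinite sequence of nontrivial finite normal subgroups, each of which centralizes the earlier ones and meets their product trivially. The odd and even terms generate two commuting infinite normal subgroups. This contradicts Proposition~\ref{prop:dichotomy} and Lemma~\ref{lem:commutator}(2).
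\end{proof}

Let $\Sigma=G/B$ be the space of blocks, with base point $s$ and its invariant probability measure. The open set $\Sigma_n=G_{v_n}s$ has measure $\theta^n$, where $\theta=b/d<1$. The section map at $v_n$ identifies $\Sigma_n$ equivariantly with $\Sigma$, and identifies $\Sigma_{n+m}$ with $\Sigma_m$. Let $\cR_n$ be the group of elements of $G_{v_n}$ which fix $\Sigma\setminus\Sigma_n$ pointwise, and put $\cK_n=\phi^n(\cR_n)$. The groups $\cK_n$ are normal in $G$. They decrease, because $\phi(\cR_{n+1})\subseteq\cR_n$.

\begin{lemma}\label{lem:regular}
There is a constant $a$ such that $\delta(\cK_n)\leq a$ for all $n$.
\end{lemma}

\begin{proof}
The union of the blocks in $\Sigma_n$ is an open neighborhood of $Z_0$. By compactness and \eqref{eq:meet}, it contains some $Z(M)$ with $\xi\in Z(M)$. Then $M\cap\St_l\subseteq\cR_n$ for large $l$. So $\cK_n$ is infinite, and hence has finite depth.

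Suppose that $g\in\cR_n\cap G_{v_{n+m}}$, and that $h\in G_{v_n}$ has $h|_{v_n}\in\cR_m$. Then $[g,h]$ fixes both $\Sigma\setminus\Sigma_n$ and $\Sigma_n\setminus\Sigma_{n+m}$ pointwise. Therefore $\cK_{n+m}\supseteq[\phi^m(\cK_n),\cK_m]$, and
\[
\delta(\cK_{n+m})\leq\max(\delta(\cK_n)-m,\ \delta(\cK_m))+c_0.
\]
Fix $m>c_0$. By induction, $\delta(\cK_{jm})\leq\delta(\cK_m)+c_0$ for all $j\geq1$.
\end{proof}

It follows that the orbit $\cR_ns$ contains $\Sigma_{n+a}$.

\begin{lemma}\label{lem:balanced}
The block group $B$ is balanced.
\end{lemma}

\begin{proof}
Refine the series $(\St_n)$ to a chief series $G=H_0\supset H_1\supset\cdots$. Each $H_i/H_{i+1}$ is a power of a simple group $S$ with $|S|\leq d!$. Put $\eta=1/(2\cdot d!)$. Suppose that $g\in G$ preserves an orbit of $H_i$ on $\Sigma$, and acts nontrivially on the set $\Omega$ of $H_{i+1}$-orbits inside it. We claim that $g$ moves a proportion at least $\eta$ of $\Omega$.

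The image $\overline H$ of $H_i$ in $\operatorname{Sym}(\Omega)$ is a transitive power of $S$, normalized by $g$. If $g$ centralizes $\overline H$, it has no fixed point. Otherwise some commutator $h=[g,x]\in\overline H$ is nontrivial, and it moves at most twice as many points as $g$. If $S$ is abelian, then $h$ has no fixed point. If not, some commutator $[h,y]$ is a nontrivial element of a simple factor of $\overline H$, and it moves at most four times as many points as $g$. This factor is normal in $\overline H$, so it acts faithfully on each of its orbits, and these have size at most $d!$. So $[h,y]$ moves a proportion at least $2/d!$ of $\Omega$. This proves the claim.

Given $n$, let $i$ be least such that the $H_i$-orbits on $\Sigma$ have measure at most $\theta^n/\eta$. An element of $\cR_n$ moves a set of measure at most $\theta^n$. By the claim and induction, it preserves every $H_i$-orbit. So the orbit $O=H_is$ contains $\cR_ns$, and hence contains $\Sigma_{n+a}$.

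Fix $l$ with $\theta^l<\eta\theta^a$, and let $n\geq l$. If $O\not\subseteq\Sigma_{n-l}$, then $\cR_{n-l}$ fixes a point of $O$ and therefore preserves $O$. This gives $O\supseteq\Sigma_{n-l+a}$, which has measure greater than $\theta^n/\eta$. Hence
\[
\Sigma_{n+a}\subseteq O\subseteq\Sigma_{n-l}.
\]
So the group $H_iB$ contains $B_{n+a}$ and is contained in $G_{v_{n-l}}B$.
\end{proof}

\subsection{Branching}

We return to the original map $f$, and apply the preceding results to $G^1$. For $k\in\Aut T$, let $k@v$ denote the automorphism which acts as $k$ below $v$ and trivially elsewhere. Define
\[
\cK=\{k\in\Aut T: k@v\in G\text{ for all }v\}.
\]
Then $\cK^d\subseteq\cK\subseteq G$. Since $G|_v=G$, the group $\cK$ is normal in $G$. Changing the paths conjugates sections at fixed vertices by elements of $G$, so it does not affect $\cK$.

\begin{proof}[Proof of Theorem~\ref{thm:branch}]
By Lemmas~\ref{lem:B} and~\ref{lem:balanced} and Proposition~\ref{prop:blocks}, the blocks of $B$ are points. So $\cR_n=\cK_n@v_n$. The normal subgroup $\bigcap_n\cK_n$ of $G^1$ is therefore contained in $\cK$. It has finite depth by Lemma~\ref{lem:regular}, so $\cK$ is infinite.

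If $\cK$ acts nontrivially on $V_l$, then the image of $G$ on $V_{n+l}$ has order at least $2^{d^n}$. This gives (1). An automorphism centralizing $G$ preserves the set of points moved by $\cK@v$, which is nonempty and lies below $v$. So it fixes every $v$. This gives (2).
\end{proof}

By Lemma~\ref{lem:commutator}(2), the group $\cK'=[\cK,\cK]$ is infinite as well.

\begin{proof}[Proof of Theorem~\ref{thm:quotients}]
Let $M\neq1$ be normal, and let $y\in M$ move a vertex $v$. The double commutators of $y$ with elements of $\cK@v$ show that $M\supseteq\cK'@v$. So $M\cap G^1$ is infinite. By Proposition~\ref{prop:dichotomy} and the PCF case of Lemma~\ref{lem:uniform}, we have $\phi^n(M\cap G^1)=G^1$ for some $n$.

Hence $MR_w\supseteq G^1_w$ for all $w\in V_n$, and each $R_w\cap\St_n$ has open image in $G/M$. These $d^n$ groups are normal in $\St_n$ and have trivial intersection, so their iterated commutator is trivial. The intersection of their images is therefore an open nilpotent subgroup of $G/M$.
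\end{proof}

\section{Specializations}\label{sec:special}

In this section $K$ is a number field and $f$ is PCF and not special. We first show that a subgroup of $A=\arb f$ is everything once its sections are large to a bounded depth. We then find finitely many local conditions which guarantee this at all levels at once.

We use $\overline K$-linear paths. Then $A|_v=A$, and $a|_v\in aG$ for all $a\in A$. In particular, $\cK$ is normal in $A$. After shrinking $U$ to be smooth and then replacing it by $\bigcup_nf^{-n}(U)$, we have $f^{-1}(U)\subseteq U$. Choose a smooth projective compactification of $U$ with strict normal crossings boundary. Spread out all of this over $\mathcal O_{K,S}$, where the finite set $S$ contains all primes of residue characteristic at most $d$. The whole tower is then \'etale over a smooth model $\mathcal U$ of $U$ with nonempty fibers.

The group $G$ is a quotient of $\pi_1(U_{\overline K})$, so it is finitely generated. The extension $\widehat K_f/K$ is unramified outside $S$. By Hermite's theorem, $A/G$ has finitely many open subgroups of each index.

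\subsection{A surjectivity criterion}

\begin{proposition}\label{prop:surjective}
There is an $m$ with the following property. Let $H\subseteq A$ be a subgroup with $HG=A$. Suppose that for every $j\geq0$ and every conjugacy class $\mathcal C$ of $A/\St_m$, some element of $H$ fixes a vertex of $V_j$ and has its section there in $\mathcal C$. Then $H=A$.
\end{proposition}

\begin{proof}
Write $\cK^{(n)}=\prod_{v\in V_n}\cK@v$, and define $\cK'^{(n)}$ in the same way. These groups are normal in $A$ and lie in $\St_n$. Choose $l$ so that $\cK$ acts nontrivially on $V_l$, and put $\overline A=A/\cK'^{(l+1)}$.

By Theorem~\ref{thm:quotients}, the image $\overline G$ of $G$ has an open characteristic nilpotent subgroup. This subgroup is finitely generated and its order involves finitely many primes, so its Frattini subgroup $\Phi$ is open in $\overline G$. Every maximal open subgroup of $\overline A$ contains $\Phi$. Those which do not contain $\overline G$ have index at most $[\overline G:\Phi]$. There are finitely many of them, since $\overline A/\Phi$ is an extension of $A/G$ by a finite group. Choose $m$ so that they all contain the image of $\St_m$. A subgroup of a finite group which meets every conjugacy class is the whole group. Hence
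\begin{quote}
$(\dagger)$: A subgroup of $A$ which surjects onto $A/G$ and meets every class of $A/\St_m$ surjects onto $\overline A$.
\end{quote}

Suppose $H\neq A$. We may enlarge $H$ to a maximal open subgroup. Let $Q$ be the primitive permutation group induced by $A$ on $A/H$. By $(\dagger)$, the group $\cK'^{(l+1)}$ has nontrivial image in $Q$. Let $n\geq l+1$ be greatest such that $\cK'^{(n)}$ has nontrivial image, and put $j=n-l$.

A nonabelian normal subgroup of a primitive group has trivial center. So the image of $\cK^{(j)}$ is the direct product of the images $Q_v$ of the groups $\cK@v$, for $v\in V_j$. The same holds at level $n$. Let $M$ be a minimal normal subgroup of $Q$ inside the image of $\cK^{(n)}$. It equals its commutator with this image, so $M=\prod_{u\in V_n}M_u$, with $M_u$ in the image of $\cK@u$. For $v\in V_j$, let $M_v\subseteq Q_v$ be the product of the $M_u$ with $u$ below $v$. It is a minimal nontrivial $A_v$-invariant subgroup.

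Since $H\cK^{(j)}=A$, the group $H\cap G$ is transitive on $V_j$. So $(\dagger)$ applies to $H|_v$ for each $v\in V_j$. The group $A_v$ acts on $Q_v$ through its section at $v$, and this action factors through $\overline A$ because $\cK'^{(n+1)}$ is trivial in $Q$. Therefore every $H_v$-invariant subgroup of $Q_v$ is $A_v$-invariant.

From now on we write $H$ also for its image in $Q$. The product of the groups $H\cap Q_v$ is normal in $Q$ and contained in $H$, so $H\cap Q_v=1$. Put $H^v=H\cap Q_vM$. Since $HM=Q$, the choice of $l$ shows that $H^v$ permutes the factors $M_u$ of $M_v$ nontrivially. We now obtain a contradiction in two cases.

Suppose $H\cap M=1$. Then $H^v$ and $H^w$ commute for $v\neq w$. The projection to $Q_v$ of $\langle H^w:w\neq v\rangle$ is an $H_v$-invariant subgroup of $M_v$, so it is $1$ or $M_v$. It cannot be $M_v$, since $H^v$ does not centralize $M_v$. So all these projections are trivial. Then $H^v\subseteq H\cap Q_v=1$, which is false.

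Suppose $H\cap M\neq1$. Then $M$ is a product of nonabelian simple groups, and $H\cap M$ projects onto each $M_v$ by invariance. By Goursat's lemma, $H\cap M$ is a product of diagonal subgroups, indexed by the parts of an $H$-invariant partition of the simple factors. A part contains at most one factor of $M_v$, since the projection is onto. It is not contained in $M_v$, since $H\cap Q_v=1$. The group $H^v$ normalizes every simple factor outside $M_v$, so it preserves every part. Hence it normalizes every simple factor of $M_v$, which is again false.
\end{proof}

\subsection{Local conditions}

For $\fp\notin S$, fix a uniformizer $\varpi$ of $K_\fp$ and a compatible system of its roots of orders prime to $\fp$. Fix a Frobenius element $\Fr_\fp\in\Gal(\overline K_\fp/K_\fp)$ which fixes these roots. For $\alpha\in U(K_\fp)$, let $[\alpha]$ be the conjugacy class in $A$ given by the action of $\Fr_\fp$ on the preimage tree of $\alpha$.

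\begin{lemma}\label{lem:local}
The map $\alpha\mapsto[\alpha]$ is locally constant on $U(K_\fp)$ and takes finitely many values.
\end{lemma}

\begin{proof}
The point $\alpha$ reduces to one of finitely many points $x$ of the compactification. Let $R$ be the completed local ring at $x$, and let $z_1\cdots z_r=0$ be the equation of the boundary in $R$. The order of $A$ is prime to $\fp$. By Abhyankar's lemma \cite[XIII.5]{SGA}, the tower over $R[1/z_1\cdots z_r]$ splits after adjoining the roots of unity and the roots of the $z_i$ of orders prime to $\fp$. So $[\alpha]$ is determined by $x$ and by the action of $\Fr_\fp$ on any compatible systems of such roots of the $z_i(\alpha)$.

Write $z_i(\alpha)=\zeta_i\varpi^{a_i}u_i$, where $\zeta_i\in K_\fp$ is a root of unity of order prime to $\fp$ and $u_i$ is a principal unit. The element $\Fr_\fp$ fixes a compatible system of roots of $\varpi^{a_i}u_i$. Thus $[\alpha]$ depends only on $(x,\zeta_1,\dots,\zeta_r)$.
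\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:open}]
Take $m$ from Proposition~\ref{prop:surjective}, and let $\mathcal C$ be a conjugacy class of $A/\St_m$. By the Chebotarev theorem for schemes (see \cite{Ek}) and Hensel's lemma, there are infinitely many $\fp\notin S$ for which $[\beta]$ maps into $\mathcal C$ for all $\beta$ in some nonempty open subset of $U(K_\fp)$. Choose such a prime $\fp=\fp_{\mathcal C}$, using different primes for different classes.

A countable union of proper subvarieties has measure zero in $U(K_\fp)$. So we may choose $\beta$ with $f^j(\beta)\in U$ for all $j$. The point $\beta$ is a $K_\fp$-rational preimage of $f^j(\beta)$. Hence each element of $[f^j(\beta)]$ fixes a vertex of $V_j$ and has its section there in $\mathcal C$. By Lemma~\ref{lem:local} there is an $r$, which we may take to be the same for all $\mathcal C$, such that every class $[f^j(\beta)]$ equals $[f^i(\beta)]$ for some $0\leq i<r$.

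By weak approximation, there is an extension $K'/K$ of degree $r$ in which every $\fp_{\mathcal C}$ splits completely and some other prime outside $S$ is totally ramified. It is linearly disjoint from $\widehat K_f$, so the arithmetic group over $K'$ is still $A$. Let $\fP_0,\dots,\fP_{r-1}$ be the primes over $\fp_{\mathcal C}$, and put
\[
W_{\fP_i}=\{\alpha\in U(K'_{\fP_i}):[\alpha]=[f^i(\beta)]\}.
\]
These sets are nonempty and open. If $\alpha\in X(K')$ lies in all of them, its Galois group $H\subseteq A$ meets $[f^j(\beta)]$ for every $j$ and every $\mathcal C$. It also surjects onto $A/G=\Gal(\widehat K_f/K)$. So $H=A$ by Proposition~\ref{prop:surjective}. The last assertion follows from Schanuel's count of points of $\PP^N(K')$ with congruence conditions.
\end{proof}

\section{Endomorphisms of projective space}\label{sec:PN}

We finish by proving the criterion for $\PP^N$ and applying it to Koch's maps.

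\begin{proof}[Proof of Proposition~\ref{prop:criterion}]
Suppose $f$ is special, with $X'$, $Y$, $g$, and $r$ as in Definition~\ref{def:special}. Put $E=\CC(X')$, and extend $f'^*$ to an automorphism $\tau$ of $\Fb$.

We first remove the cover. The fields $\tau^n(E)F$ decrease, so they stabilize at a field $E'$ with $\tau(E')F=E'$. The Galois closure of $E'/F$ is then equal to its own pullback by $f^r$. The compositum $E''$ of its pullbacks by $f^0,\dots,f^{r-1}$ is equal to its own pullback by $f$. So the finite set of branch hypersurfaces of $E''$ is forward invariant, and if it contains $P$, then it contains every multiplicity one component of $f^*P$. All its members are post-critical, since otherwise it would contain infinitely many preimages of one of them. By hypothesis (2) it contains no cycle, so it is empty. As $\PP^N$ is simply connected, $E''=F$. Hence $\tau^n(\CC(Y))\subseteq F$ for some $n$, and we may assume that $X'=\PP^N$.

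Suppose $Y$ is semiabelian of dimension $N$. An invariant top form on $Y$ pulls back to a nonzero rational form $\omega$ with $f^{r*}\omega\in\CC^\times\omega$. If $f^r$ maps $Q$ to $P$ with ramification index $e$, then
\[
\operatorname{ord}_Q\omega+1=e(\operatorname{ord}_P\omega+1).
\]
So the polar locus of $\omega$, which is nonempty, is totally invariant under $f^r$.

Suppose instead that $0<\dim Y<N$. Replacing $\CC(Y)$ by its algebraic closure in $F$, we may assume that the general fiber is irreducible. Take $Y$ to be the normalization of the closure of the set of general fibers in the Chow variety. Pushforward of cycles by $f^r$ is a morphism on $Y$ with finite fibers, and it sends the cycle of $y$ to a fixed multiple of the cycle of $g(y)$. So $g$ is a finite morphism.

Let $\widehat X$ be the normalized graph of $\PP^N\dashrightarrow Y$. It has a birational projection $p$ to $\PP^N$, and a finite surjective self-map $\widehat f$ induced by $f^r\times g$. There is no nonconstant morphism $\PP^N\to Y$. So the set $Z=\{x:\dim p^{-1}(x)>0\}$ is nonempty, proper, and closed. The map $\widehat f$ is open and closed, and the fibers of $p$ are connected. Hence $\widehat f$ maps $p^{-1}(x)$ finitely onto $p^{-1}(f^r(x))$, and $Z$ is totally invariant under $f^r$.

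In either case, the union of the preimages of the totally invariant set under $f^0,\dots,f^{r-1}$ contradicts hypothesis (1).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:koch}]
In the coordinates $x_i=z_i-z_0$ with $i\neq0$, the map $f$ is the $q$th power map followed by a linear automorphism. Its critical hypersurfaces are $z_i=z_0$, and it maps $z_i=z_j$ onto $z_{i+1}=z_{j+1}$. So $f$ is PCF, and its post-critical hypersurfaces are the hyperplanes $z_i=z_j$.

Since $m\geq3$, each cycle of these contains some $z_{i+1}=z_{j+1}$ with $i,j\neq0$. Its pullback contains $x_i=\zeta x_j$ with multiplicity one, for any $\zeta\neq1$ with $\zeta^q=1$. This verifies hypothesis (2).

Suppose a nonempty proper closed set is totally invariant. Its components of least codimension $c$ are permuted by $f$. Comparing degrees, the product of the generic local degrees along a cycle of $r$ such components is $q^{rc}$. The local degree at a point is $q^s$, where $s$ is the number of vanishing coordinates $x_i$. So each component in the cycle is a coordinate subspace. That is, it is the locus where the $z_i$ with $i\in S$ coincide, for some set $S\ni0$ with $|S|\geq2$. Its image is the locus given by $S+1$. So every translate of $S$ contains $0$, and $S=\ZZ/m\ZZ$. This locus is empty, a contradiction. Thus hypothesis (1) holds as well.
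\end{proof}

\end{document}
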